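\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^2_\ell}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\FC}{\mathcal FC_b^\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\tc}{\tilde\chi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Law}{Law}

\begin{document}
\title{\bf Strong uniqueness for the stochastic quantization of $P(\Phi)_2$: all polynomials and all Gibbs states}
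\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}

We prove that the generator of the stochastic quantization of $P(\Phi)_2$, defined on smooth cylinder functions, is essentially self-adjoint and $L^r$-unique for every $1\le r<\infty$, in finite and in infinite volume. In particular it is Markov unique. The interaction is any polynomial of even degree at least four with positive leading coefficient. On the plane the reference measure is any Gibbs state, with no condition at infinity. Earlier results of this strength concern the quartic interaction and, on the plane, the limit of the cut-off measures. We also show that every Gibbs state is tempered, and that weak solutions are unique in law for every initial law which is absolutely continuous with respect to a Gibbs state.

\medskip
\noindent{\footnotesize{\bf Mathematics Subject Classification}: 60H15, 47B25, 81T08}

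\noindent{\footnotesize{\bf Keywords}: stochastic quantization, Markov uniqueness, essential self-adjointness, Gibbs states, Wick powers}

\section{Introduction}

Let $M$ be a two-dimensional torus or the plane $\R^2$. We study the equation
\begin{equation}\label{sqe}
dX=(AX-\wick{p(X)})\,dt+\sqrt2\,dW,
\end{equation}
where $A=\Delta-1$, $W$ is a cylindrical Wiener process on $L^2(M)$, and $p=P'$ for a real polynomial $P$ of degree $2N\ge4$ with positive leading coefficient. The colons denote Wick ordering. The factor $\sqrt2$ can be changed by rescaling the field.

Equation \eqref{sqe} is the dynamics which the program of Parisi and Wu [PW81] attaches to the $P(\Phi)_2$ field
\[
\nu(d\phi)\propto\exp\Big(-\int_M\wick{P(\phi)}\,dx\Big)\mu(d\phi),
\]
where $\mu$ is the Gaussian measure with covariance $(-A)^{-1}$. On the torus this formula defines a probability measure. On the plane it is replaced by the Dobrushin--Lanford--Ruelle (DLR) equations. Their solutions are the Gibbs states [GRS75], and there may be more than one. Solutions of \eqref{sqe} were constructed by Dirichlet forms in [AR91], and by pathwise methods in [DD03] on the torus and in [MW17] for $N=2$ on the plane.

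On smooth cylinder functions the generator of \eqref{sqe} is
\begin{equation}\label{gen}
LF(\phi)=\operatorname{Tr}D^2F(\phi)+\la A\phi-\wick{p(\phi)},DF(\phi)\ra .
\end{equation}
The uniqueness problem asks whether this formula determines the dynamics. The operator $L$ is \emph{Markov unique} if exactly one of its self-adjoint extensions in $L^2(\nu)$ generates a sub-Markovian semigroup. It is \emph{$L^r$-unique} if exactly one $C_0$-semigroup on $L^r(\nu)$ has a generator extending $L$. For symmetric $L$, $L^2$-uniqueness is the same as essential self-adjointness, also called \emph{strong uniqueness}, and it implies Markov uniqueness; see [Ebe99].

These properties were first established for a version of \eqref{sqe} with smoothed noise in finite volume [LR98, DT00] and in one space dimension [KR07, AKR12]. For \eqref{sqe} itself, R\"ockner, Zhu and Zhu [RZZ17] proved uniqueness among quasi-regular Dirichlet forms, and uniqueness of weak solutions among Markov processes for which $\nu$ is subinvariant. They left the unrestricted problem open. For the quartic interaction, $L^r$-uniqueness for $1\le r<\infty$ was later proved by Da Prato and Debussche [DD20] on the torus. Nagoji [Nag26] recently proved it on the plane, for the measure obtained as the limit of the cut-off $\Phi^4_2$ measures. These two papers are the closest to ours. Both rely on estimates for the linearized $\Phi^4_2$ equation, which in [Nag26] come from a stopping time argument of Kunick and Tsatsoulis [KT25].

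We solve the problem for every $P$ and every Gibbs state. Our results are the following.
\begin{itemize}
\item $L$ is $L^r$-unique for all $1\le r<\infty$, essentially self-adjoint and Markov unique, on the torus (Theorem \ref{torus}) and on the plane (Theorem \ref{plane}). On the plane $\nu$ may be any Gibbs state or any limit of cut-off measures. We assume no smallness of the coupling, no symmetry of $P$, and no translation invariance, moment bound or growth condition for $\nu$. The $L^r$-uniqueness also holds for every infinitesimally invariant measure that is regular in the local sense of Definition \ref{reg}.
\item All these measures are tempered, with bounds depending only on $P$ (Theorem \ref{gibbs}).
\item For every initial law absolutely continuous with respect to $\nu$, the weak solution of \eqref{sqe} is unique in law (Theorem \ref{weak}). The Markov property and the subinvariance of $\nu$, which are hypotheses in [RZZ17], become conclusions.
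\end{itemize}

As in [LR98, DD20, Nag26], we solve an approximating Kolmogorov equation and control the error by a gradient bound. The difference lies in the approximation. We never estimate the linearization of \eqref{sqe}. Instead we change the nonlinearity on an exceptional set of fields, so that its derivative is bounded below by $-C\log^{N-1}(1/\eps)$ at \emph{every} field, up to a form-small term. This gives a deterministic gradient bound of order $\exp(C\log^{N-1}(1/\eps))$. The exceptional set has probability of order $\exp(-c\eps^{-\vartheta})$, so the error vanishes whatever the degree of $P$. The comparison of these two rates goes back to Nelson's stability estimate [Nel66]. The change is made separately in each unit square, and this makes the gradient decay exponentially in space; compare the propagation speed estimate in [BDW25].

To estimate the exceptional set under an arbitrary Gibbs state, we construct a stationary solution by the superposition principle [Tre16] and identify it with a solution of the shifted equation of [DD03], as in [RZZ17]. We then prove a local bound which is independent of initial and boundary data. Bounds of this kind were obtained by Moinat and Weber [MoW20] for $\Phi^4_3$. Our proof for general $P$ uses a rescaling argument of the type found in [PQS07].

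Section 2 contains the notation and the known estimates that we use. Section 3 constructs the approximation on tori, with constants independent of the volume, and treats the finite volume case. Section 4 proves the bounds for Gibbs states, the theorem on the plane, and the uniqueness of weak solutions.

\section{Preliminary}

We write $n=2N-1$ and $p(x)=\sum_{k=0}^nb_kx^k$, so that $b_n>0$. The torus is $\T=\R^2/\ell\mathbb Z^2$ with an integer $\ell\ge20$. Any other side length is reduced to this case by a dilation, which changes $P$ within the same class and multiplies $L$ by a constant. The open disc of radius $R$ about the origin is $O_R$. Constants $C,c>0$ may change from line to line.

\medskip\noindent{\bf Function spaces}

Let $\|\cdot\|_\alpha$ be the norm of the Besov space $B^\alpha_{\infty,\infty}$, and let $\C^\alpha$ be the closure of $C_c^\infty$ in it. The norm of $H^s$ is $\|(-A)^{s/2}\cdot\|_{L^2}$. Fix an even function $0\le\rho\in C_c^\infty(O_1)$ with integral one. For $0<\eps\le1/4$ put $u_\eps=\eps^{-2}\rho(\cdot/\eps)*u$. The following estimates on $\R^2$ are standard; see [BCD11, Chapter 2].

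\begin{lemma}\label{besov}
{\rm(i)} If $0<s<\alpha$, then $\|uv\|_{-s}\le C\|u\|_{-s}\|v\|_\alpha$ and $\|uv\|_\alpha\le C\|u\|_\alpha\|v\|_\alpha$.

{\rm(ii)} If $s_1,s_2<1$ and $s_1+s_2>0$, then $\|uv\|_{H^{s_1+s_2-1}}\le C\|u\|_{H^{s_1}}\|v\|_{H^{s_2}}$.

{\rm(iii)} If $s>0$ and $0<t\le T$, then $\|e^{t\Delta}u\|_{\alpha+s}\le C_Tt^{-s/2}\|u\|_\alpha$ and
\[
\|e^{t\Delta}u\|_{L^\infty}+t^{1/2}\|\nabla e^{t\Delta}u\|_{L^\infty}\le C_Tt^{-s/2}\|u\|_{-s}.
\]

{\rm(iv)} If $0<s\le1$, then $\|u_\eps\|_{L^\infty}\le C\eps^{-s}\|u\|_{-s}$, $\|u_\eps-u\|_{\alpha-s}\le C\eps^s\|u\|_\alpha$ and $\|u_\eps-u\|_{H^{\alpha-s}}\le C\eps^s\|u\|_{H^\alpha}$.

{\rm(v)} If $s'<s$ and $u$ is supported in a square of side $4$, then $\|u\|_{H^{-s}}\le C\|u\|_{-s'}$.
\end{lemma}

Fix $0\le\chi\in C_c^\infty((-1,1)^2)$ whose integer translates $\chi_j=\chi(\cdot-j)$ sum to one. Then $\int\chi=1$. Fix also $\tc\in C_c^\infty((-2,2)^2)$ equal to one on $[-3/2,3/2]^2$, and put $\tc_j=\tc(\cdot-j)$ and $Q_j=j+[-2,2]^2$. On the torus $j$ runs over $(\mathbb Z/\ell\mathbb Z)^2$, and the norms of a distribution supported in $Q_j$ are taken in $\R^2$. By interpolation between $s=0$ and $s=2$,
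\begin{equation}\label{loc}
\sum_j\|\tc_jh\|_{H^s}^2\le C\|h\|_{H^s(\T)}^2,\qquad0\le s\le2,
\end{equation}
with $C$ independent of $\ell$.

\medskip\noindent{\bf Wick powers}

The Hermite polynomials are defined by $e^{tx-ct^2/2}=\sum_kt^kH_k(x;c)/k!$. They satisfy $\partial_xH_k=kH_{k-1}$ and
\begin{equation}\label{binom}
H_k(x+y;c)=\sum_{l=0}^k\binom klH_l(x;c)y^{k-l}.
\end{equation}
Let $c_\eps=\int\phi_\eps(0)^2\mu(d\phi)\le C\log(1/\eps)$, and put
\[
\wick{\phi_\eps^k}=H_k(\phi_\eps;c_\eps),\qquad p_\eps(x)=\sum_{k=0}^nb_kH_k(x;c_\eps).
\]

\begin{definition}\label{reg}
Let $\pi$ be a probability measure on $\mathcal D'(M)$ and let $O\subset M$ be open.

(i) $\pi$ is \emph{regular in $O$} if $\varphi\,\wick{\phi_\eps^k}$ converges in $L^2(\pi;\C^{-1/2})$ as $\eps\to0$, for all $\varphi\in C_c^\infty(O)$ and $1\le k\le n$. The limits define $\wick{\phi^k}$ and $\wick{p(\phi)}$ on $O$.

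(ii) $\pi$ satisfies $(R_j)$ if for every $s>0$ there are $C,\gamma,\kappa>0$ such that
\[
\big\|\,\|\tc_j\wick{\phi_\eps^k}\|_{-s}\big\|_{L^q(\pi)}\le Cq^\gamma,\qquad
\big\|\,\|\tc_j(\wick{\phi_\eps^k}-\wick{\phi_\delta^k})\|_{-s}\big\|_{L^q(\pi)}\le Cq^\gamma\eps^\kappa
\]
for all $1\le k\le n$, $q\ge1$ and $0<\delta\le\eps\le1/4$. It is \emph{uniformly regular} if $(R_j)$ holds for all $j$ with constants independent of $j$.
\end{definition}

When $O$ is not mentioned, $O=M$. A uniformly regular measure is regular, and the bounds in $(R_j)$ extend to the limits $\wick{\phi^k}$. The convergence holds almost surely along $\eps=2^{-i}$, so $\wick{\phi^k}$ is given by the same Borel map for all such measures.

We use the following Gaussian facts. For the first two with fixed $q$, see [DD03], [RZZ17, Sections 3.1 and 4.1] and [MW17, Section 5]. The dependence on $q$ follows from hypercontractivity in a fixed Wiener chaos. The third is Nelson's estimate; see [S74, Chapter V].

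\begin{lemma}\label{gauss}
{\rm(i)} $\mu$ is uniformly regular.

{\rm(ii)} The process $Z_t=\sqrt2\int_{-\infty}^te^{(t-s)A}dW_s$ is stationary with law $\mu$. For $\varphi\in C_c^\infty(M)$ and $s>0$, the process $\varphi\,\wick{Z_t^k}$ has a continuous version in $\C^{-s}$, and for every bounded interval $I$
\[
\Big\|\sup_{t\in I}\|\varphi\,\wick{Z_t^k}\|_{-s}\Big\|_{L^q}\le Cq^{k/2},\qquad q\ge1.
\]

{\rm(iii)} For every bounded Borel set $\Lambda$, both $V_\Lambda=\int_\Lambda\wick{P(\phi)}\,dx$ and $e^{-V_\Lambda}$ belong to $L^q(\mu)$ for all $q<\infty$.
\end{lemma}

\noindent{\bf The generator}

Let $\FC(O)$ be the space of functions $F(\phi)=f(\phi(h_1),\dots,\phi(h_k))$ with $h_i\in C_c^\infty(O)$ and $f\in C_b^\infty(\R^k)$. Put $DF=\sum_i\partial_if\,h_i$. For a measure $\nu$ which is regular in $O$, formula \eqref{gen} means
\[
LF=\sum_{i,i'}\partial_i\partial_{i'}f\,\la h_i,h_{i'}\ra+\sum_i\partial_if\,\beta_{h_i},\qquad\beta_h(\phi)=\la A\phi-\wick{p(\phi)},h\ra .
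\]
We call $\nu$ \emph{infinitesimally invariant in $O$} if $\int LF\,d\nu=0$ for all $F\in\FC(O)$. We call it \emph{symmetrizing in $O$} if
\begin{equation}\label{ibp}
\int\la DF,h\ra\,d\nu=-\int F\beta_h\,d\nu,\qquad F\in\FC(O),\ h\in C_c^\infty(O).
\end{equation}
In that case $\int G\,LF\,d\nu=-\int\la DF,DG\ra\,d\nu$, so $L$ is symmetric and $\nu$ is infinitesimally invariant.

\begin{lemma}\label{cm}
Let $O\subset\Lambda$ with $O$ open and $\Lambda$ bounded. Let $\Psi\ge0$ be a bounded measurable function with $\Psi(\cdot+h)=\Psi$ $\mu$-a.e.\ for every $h\in C_c^\infty(O)$. If $\nu=\Psi e^{-V_\Lambda}\mu$ is a probability measure, then it is uniformly regular, and it is symmetrizing in $O$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{gauss} and the Cauchy--Schwarz inequality. For $h\in C_c^\infty(O)$ the Cameron--Martin formula gives
\[
\int F(\phi-th)\,d\nu=\int F\,\Psi\exp\Big(t\phi(Ah)-\tfrac{t^2}2\|h\|_{H^1}^2-V_\Lambda(\phi+th)\Big)d\mu .
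\]
By \eqref{binom} the exponent is a polynomial in $t$ with coefficients in every $L^q(\mu)$, and its linear coefficient is $\beta_h$. The exponential is bounded in $L^2(\mu)$ for $|t|\le1$, by Lemma \ref{gauss}(iii) and the Cameron--Martin formula. We may therefore differentiate at $t=0$, which gives \eqref{ibp}.
\end{proof}

\section{Finite volume case}

In this section $M=\T$. In Sections 3.1 and 3.2 the constants $C$ do not depend on $\ell,j,\eps,\delta$, and we use nothing about $c_\eps$ except $0\le c_\eps\le C\log(1/\eps)$. This will allow us to apply the results to the plane.

\subsection{A truncated drift}

The substitution $x=(1+c_\eps)^{1/2}y$ turns $(1+c_\eps)^{1-N}p_\eps'(x)$ into a polynomial in $y$ of even degree, with leading coefficient $nb_n$ and bounded lower coefficients. Hence
\[
p_\eps'\ge-K_\eps,\qquad K_\eps:=C\log^{N-1}(1/\eps).
\]
Put
\[
a=\frac1{8N},\qquad\lambda=\eps^{-a}.
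\]
Then $na<1/4$ and $|H_k(x;c_\eps)|\le C(|x|+\lambda)^k$. Choose a smooth function $\tau$ with $0\le\tau'\le1$ and $\tau(x)=x$ for $|x|\le\lambda$, which is constant on $(-\infty,-2\lambda]$ and on $[2\lambda,\infty)$. The function $\tilde p=p_\eps\circ\tau$ satisfies
\begin{equation}\label{ptilde}
\tilde p'\ge-K_\eps,\qquad|\tilde p|+|\tilde p'|\le C\eps^{-1/4}.
\end{equation}
Fix a smooth $\theta:\R\to[0,1]$ equal to one on $(-\infty,2N]$ and to zero on $[4N,\infty)$. For $0<\delta\le\eps$ and a distribution $\psi$ define
\begin{align*}
d_k(\psi)&=\wick{\psi_\delta^k}-\wick{\psi_\eps^k}\qquad(\text{so that }d_0=0),\\
G_j(\psi)&=\sum_{k=1}^n\|\chi_jd_k(\psi)\|_{H^{-ka}}^2+\int\chi_j\,(\psi_\eps/\lambda)^{8N}dx,\\
B_j(\psi)&=\chi_j\tilde p(\psi_\eps)+\theta(G_j(\psi))\sum_{k=1}^nb_k\chi_jd_k(\psi).
\end{align*}
The function $B_j(\psi)$ is supported in $\supp\chi_j$ and depends only on $\tc_j\psi$. The first lemma describes its derivative, and the second shows that it is close to the true nonlinearity.

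\begin{lemma}\label{deriv}
For every $\psi$ we have $\|B_j(\psi)\|_{H^{-1/4}}\le C\eps^{-1/4}$ and
\[
DB_j(\psi)h=\chi_j\tilde p'(\psi_\eps)h+S_jh,\qquad|\la S_jh,g\ra|\le C\|\tc_jh\|_{H^{1-a}}\|\tc_jg\|_{H^{1/4}}.
\]
\end{lemma}

\begin{proof}
On $\{G_j\le4N\}$ we have $\|\chi_jd_k\|_{H^{-ka}}\le C$. Since $ka<1/4$, the first bound follows from \eqref{ptilde}. Next,
\[
S_jh=\chi_j\tilde p'(\psi_\eps)(h_\eps-h)+\theta(G_j)\sum_kb_k\chi_jDd_k\,h+\theta'(G_j)(DG_j\,h)\sum_kb_k\chi_jd_k .
\]
By locality it suffices to show $\|S_jh\|_{H^{-1/4}}\le C$ for $h$ on $\R^2$ with $\|h\|_{H^{1-a}}\le1$. Lemma \ref{besov}(iv) and the embedding $H^{1/2}\subset L^4$ give
\[
\|h_\eps-h\|_{L^2}+\|h_\delta-h_\eps\|_{L^4}\le C\eps^{1/4}.
\]
So the first term of $S_jh$ is bounded in $L^2$ by \eqref{ptilde}. The other two vanish unless $G_j\le4N$, which we now assume. We have
\[
\chi_jDd_k\,h=k\,(\chi_jd_{k-1})h_\delta+k\,\chi_j\wick{\psi_\eps^{k-1}}\,(h_\delta-h_\eps).
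\]
The first summand is bounded in $H^{-ka}$ by Lemma \ref{besov}(ii) with $s_1=-(k-1)a$ and $s_2=1-a$. The last term of $G_j$ gives $\|\chi_j\wick{\psi_\eps^{k-1}}\|_{L^4}\le C\lambda^{k-1}\le C\eps^{-1/4}$, so the second summand is bounded in $L^2$. Thus $\|\chi_jDd_k\,h\|_{H^{-ka}}\le C$. Finally, by H\"older's inequality and $H^{1-a}\subset L^{8N}$,
\[
|DG_j\,h|\le2\sum_k\|\chi_jd_k\|_{H^{-ka}}\|\chi_jDd_k\,h\|_{H^{-ka}}+C\lambda^{-1}\|h_\eps\|_{L^{8N}}\le C.\qedhere
\]
\end{proof}

\begin{lemma}\label{consist}
Let $\pi$ be uniformly regular, on the torus or on the plane, and let $1\le r<\infty$. There are $C,c,\vartheta>0$, independent of $j$ and $\eps$, such that
\[
\limsup_{\delta\to0}\big\|\,\|\chi_j\wick{p(\phi)}-B_j(\phi)\|_{H^{-1/4}}\big\|_{L^r(\pi)}\le C\exp(-c\eps^{-\vartheta}).
\]
\end{lemma}

\begin{proof}
Put
\[
\xi=\lambda^{-1}\sup_{\supp\chi_j}|\phi_\eps|+\sum_k\|\chi_jd_k(\phi)\|_{H^{-ka}}.
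\]
If $\xi\le1$, then $G_j\le2N$ and $\tilde p(\phi_\eps)=p_\eps(\phi_\eps)$ on $\supp\chi_j$. Hence $B_j(\phi)=\chi_jp_\delta(\phi_\delta)$ on $\{\xi\le1\}$. By Lemma \ref{besov}(iv) and (v),
\[
\xi\le C\eps^{a/2}\|\tc_j\phi\|_{-a/2}+C\sum_k\|\tc_jd_k(\phi)\|_{-a/2}.
\]
So $(R_j)$ gives $\|\xi\|_{L^q(\pi)}\le Cq^\gamma\eps^\kappa$ for some $\gamma,\kappa>0$ and all $q\ge1$, uniformly in $\delta\le\eps$. Markov's inequality with $q=c\eps^{-\kappa/\gamma}$ yields $\pi(\xi>1)\le C\exp(-c\eps^{-\kappa/\gamma})$. By Lemma \ref{deriv},
\begin{align*}
\|\chi_j\wick{p(\phi)}-B_j(\phi)\|_{H^{-1/4}}\le{}&\|\chi_j(\wick{p(\phi)}-p_\delta(\phi_\delta))\|_{H^{-1/4}}\\
&+1_{\{\xi>1\}}\big(\|\chi_jp_\delta(\phi_\delta)\|_{H^{-1/4}}+C\eps^{-1/4}\big).
\end{align*}
The first term tends to zero in $L^r(\pi)$ as $\delta\to0$. The second is estimated by the Cauchy--Schwarz inequality and $(R_j)$.
\end{proof}

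\subsection{Gradient estimates}

Let $J$ be any set of sites and put $B=\sum_{j\in J}B_j$. By Lemma \ref{deriv}, \eqref{ptilde} and \eqref{loc},
\begin{equation}\label{crude}
|\la DB(\psi)h,g\ra|\le C\eps^{-1/4}\|h\|_{H^{1-a}}\|g\|_{H^{1/4}}.
\end{equation}
Let $\mathcal H_m$ be the span of the eigenfunctions of $-A$ with eigenvalue at most $m^2$. Let $(e_i)$ be a real orthonormal basis of $\mathcal H_m$ and $\Pi_m$ the orthogonal projection onto it. Given $\zeta\in C^\infty(\T)$, consider the finite-dimensional equation
\[
d\Psi=(A\Psi-\Pi_mB(\Psi))\,dt+\sqrt2\,\Pi_m(\zeta\,dW),\qquad\Psi_0=\psi\in\mathcal H_m.
\]
The map $\Pi_mB$ is smooth on $\mathcal H_m$, with bounded derivatives of all orders. This is clear for the terms $\chi_j\tilde p(\psi_\eps)$. The other terms are smooth compactly supported functions of $(\psi_\delta,\psi_\eps)\in\mathcal H_m^2$. Indeed, $G_j\le4N$ bounds $\int\chi_j\psi_\eps^{8N}$ and $\|\chi_j(\psi_\delta-\psi_\eps)\|_{H^{-a}}$, and a trigonometric polynomial which vanishes on an open set is zero.

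Let $F(\phi)=f(\phi(g_1),\dots,\phi(g_k))\in\FC$ and put $U(t,\psi)=\E F(\Psi_t)$. By the standard theory of stochastic flows, $U$ and all its derivatives in $\psi$ are continuous and bounded on $[0,T]\times\mathcal H_m$. Moreover $|U|\le\|F\|_\infty$ and
\begin{equation}\label{kolm}
\partial_tU=\sum_{i,i'}\la\zeta e_i,\zeta e_{i'}\ra\,\partial_i\partial_{i'}U+\la A\psi-B(\psi),DU\ra,\qquad DU\in\mathcal H_m.
\end{equation}

\begin{proposition}\label{grad}
Let $w\ge1$ be a Lipschitz function on $\T$ with $|\nabla w|\le w$, and let $T>0$. Put
\[
C_F=\sum_i\|\partial_if\|_\infty\big(\|wg_i\|_{L^2}+\|g_i\|_{H^2}\big),\qquad\Gamma_\eps=\eps^{-1}e^{K_\eps T}.
\]
There is $m_0=m_0(\eps,\ell,w,F)$ such that for $m\ge m_0$, $t\le T$ and $\psi\in\mathcal H_m$,
\[
\|w\,DU(t,\psi)\|_{L^2}+\|DU(t,\psi)\|_{H^{1+a/2}}\le C_TC_F\Gamma_\eps .
\]
The constant $C_T$ does not depend on $\ell,J,\zeta,w,\eps,\delta$ or $m$.
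\end{proposition}

\begin{proof}
Differentiating the flow gives $DU(t,\psi)=\E\,\eta(t)$, where for each path of $\Psi$ the function $\eta:[0,t]\to\mathcal H_m$ solves the adjoint linearized equation
\[
\dot\eta(s)=A\eta(s)-\Pi_mDB(\Psi_{t-s})^*\eta(s),\qquad\eta(0)=\Pi_mDF(\Psi_t).
\]
We bound $\eta$ for every path. For large $m$ we have $\|w\eta(0)\|_{L^2}\le2C_F$, and always $\|\eta(0)\|_{H^2}\le C_F$. Now
\[
\frac12\frac d{ds}\|w\eta\|_{L^2}^2=\la A\eta,w^2\eta\ra-\la DB(w^2\eta),\eta\ra+\la DB(1-\Pi_m)(w^2\eta),\eta\ra,
\]
where $DB$ is evaluated at $\Psi_{t-s}$. The first term satisfies
\[
\la A\eta,w^2\eta\ra=-\|w\eta\|_{H^1}^2+\int|\nabla w|^2\eta^2\le-\|w\eta\|_{H^1}^2+\|w\eta\|_{L^2}^2.
\]
On $Q_j$ the weight $w$ is comparable to $w(j)$. Lemma \ref{deriv} and interpolation therefore give
\[
|\la S_j(w^2\eta),\eta\ra|\le C\|\tc_jw^2\eta\|_{H^1}\|\tc_j\eta\|_{H^1}^{1/4}\|\tc_j\eta\|_{L^2}^{3/4}\le C\|w\eta\|_{H^1(Q_j)}^{5/4}\|w\eta\|_{L^2(Q_j)}^{3/4}.
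\]
The squares $Q_j$ have bounded overlap. By Young's inequality and \eqref{ptilde},
\[
-\la DB(w^2\eta),\eta\ra\le\tfrac12\|w\eta\|_{H^1}^2+(K_\eps+C)\|w\eta\|_{L^2}^2.
\]
By \eqref{crude}, the third term is at most
\[
C\eps^{-1/4}m^{-a}\|w^2\eta\|_{H^1}\|\eta\|_{H^1}\le C\eps^{-1/4}m^{-a}(\max w)\|w\eta\|_{H^1}^2,
\]
which is at most $\frac12\|w\eta\|_{H^1}^2$ for large $m$. Gronwall's lemma now yields
\begin{equation}\label{l2}
\|\eta(s)\|_{L^2}\le\|w\eta(s)\|_{L^2}\le C_TC_Fe^{K_\eps T},\qquad s\le t.
\end{equation}

Let $\sigma=\sup_{s\le t}\|\eta(s)\|_{H^{1+a/2}}$, which is finite. By \eqref{crude},
\[
\|DB^*\eta\|_{H^{a-1}}\le C\eps^{-1/4}\|\eta\|_{H^{1/4}}\le C\eps^{-1/4}\|\eta\|_{L^2}^{3/4}\sigma^{1/4}.
\]
The norm of $e^{sA}:H^{a-1}\to H^{1+a/2}$ is at most $Cs^{-1+a/4}$, which is integrable at zero. Duhamel's formula and \eqref{l2} give
\[
\sigma\le C_F+C_T\eps^{-1/4}\big(C_Fe^{K_\eps T}\big)^{3/4}\sigma^{1/4}.
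\]
Hence $\sigma\le C_TC_F\eps^{-1/3}e^{K_\eps T}$. Taking expectations completes the proof.
\end{proof}

Since $\log\Gamma_\eps=O(\log^{N-1}(1/\eps))$, for all $c,\vartheta,k>0$ we have
\begin{equation}\label{nelson}
\lim_{\eps\to0}\Gamma_\eps\,\eps^{-k}\exp(-c\eps^{-\vartheta})=0.
\end{equation}

\subsection{Strong uniqueness}

A \emph{time-dependent cylinder function} is a function $u(t,\phi)=f(t,\phi(h_1),\dots,\phi(h_k))$, $0\le t\le T$, with $h_i\in C_c^\infty(M)$. Here $f(t,x)$ and all its derivatives in $x$ are bounded and continuous, and $\partial_tf$ is continuous with at most linear growth in $x$.

\begin{proposition}\label{approx}
Let $\pi$ be uniformly regular, $F\in\FC$, $T>0$ and $1\le r<\infty$. There are time-dependent cylinder functions $u_i$ with $|u_i|\le\|F\|_\infty$ such that
\begin{equation}\label{app}
u_i(0)\to F\quad\text{and}\quad\sup_{t\le T}|\partial_tu_i-Lu_i|\to0\qquad\text{in }L^r(\pi).
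\end{equation}
\end{proposition}

\begin{proof}
Take $J$ to be the set of all sites, $\zeta=w=1$, and $u(t,\phi)=U(t,\Pi_m\phi)$. Since $\Pi_m$ commutes with $A$, \eqref{kolm} gives
\[
\partial_tu-Lu=\sum_j\la\chi_j\wick{p(\phi)}-B_j(\Pi_m\phi),DU(t,\Pi_m\phi)\ra .
\]
By Proposition \ref{grad}, for large $m$,
\[
\sup_{t\le T}|\partial_tu-Lu|\le C\Gamma_\eps\sum_j\|\chi_j\wick{p(\phi)}-B_j(\Pi_m\phi)\|_{H^{-1/4}}.
\]
As $m\to\infty$, the functions $(\Pi_m\phi)_\delta$ and $(\Pi_m\phi)_\eps$ converge uniformly to $\phi_\delta$ and $\phi_\eps$. So $B_j(\Pi_m\phi)\to B_j(\phi)$ in $H^{-1/4}$ for every $\phi$, and the convergence is bounded by Lemma \ref{deriv}. Also $u(0,\phi)=F(\Pi_m\phi)\to F(\phi)$ boundedly. We let first $m\to\infty$, then $\delta\to0$, and then $\eps\to0$. By Lemma \ref{consist} and \eqref{nelson} the error tends to zero in $L^r(\pi)$, and a diagonal sequence satisfies \eqref{app}.
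\end{proof}

\begin{theorem}\label{torus}
Let $\nu=e^{-V_M}\mu/\int e^{-V_M}d\mu$ be the $P(\Phi)_2$ measure on the torus.

{\rm(i)} For every $1\le r<\infty$, the operator $(L,\FC)$ is closable in $L^r(\nu)$. Its closure $\bar L$ generates a Markov $C_0$-semigroup $(T_t)$ of contractions which leaves $\nu$ invariant. No other $C_0$-semigroup on $L^r(\nu)$ has a generator extending $L$.

{\rm(ii)} $(L,\FC)$ is essentially self-adjoint in $L^2(\nu)$. In particular it is Markov unique.
\end{theorem}

\begin{proof}
By Lemma \ref{cm}, $\nu$ is uniformly regular and symmetrizing. For (i) we use only uniform regularity, infinitesimal invariance and Proposition \ref{approx}.

For a smooth convex function $\Phi$ and $F\in\FC$ we have $L\Phi(F)=\Phi'(F)LF+\Phi''(F)\|DF\|_{L^2}^2$. Integration gives $\int\Phi'(F)LF\,d\nu\le0$. By convexity,
\begin{equation}\label{convex}
\int\Phi(F)\,d\nu\le\int\Phi(F-tLF)\,d\nu,\qquad t>0.
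\end{equation}
By approximation this holds for $\Phi(x)=|x|^r$, $(x-1)_+$ and $x_-$. The first choice shows that $L$ is dissipative. As it is densely defined, it is well defined on $\nu$-classes and closable.

We claim that $(1-L)\FC$ is dense in $L^r(\nu)$. Let $v$ in the dual space $L^{r'}(\nu)$ annihilate it. Fix $F$ and $T$, take $u_i$ from Proposition \ref{approx} with $\pi=\nu$, and put $\mathcal R_i=\partial_tu_i-Lu_i$. Since $\int vLu_i\,d\nu=\int vu_i\,d\nu$,
\[
\frac d{dt}\Big(e^{-t}\int vu_i(t)\,d\nu\Big)=e^{-t}\int v\mathcal R_i(t)\,d\nu .
\]
Integrating over $[0,T]$ and letting $i\to\infty$, we obtain
\[
\Big|\int vF\,d\nu\Big|\le e^{-T}\|F\|_\infty\|v\|_{L^1(\nu)}.
\]
As $T$ and $F$ are arbitrary, $v=0$.

By the Lumer--Phillips theorem, $\bar L$ generates a contraction semigroup. Its resolvent is sub-Markovian by the other two choices of $\Phi$ in \eqref{convex}. Moreover $L1=0$, and $\int\bar LF\,d\nu=0$ on the domain of $\bar L$. So $T_t1=1$ and $\nu$ is invariant. Any generator extending $L$ is closed and thus extends $\bar L$. It equals $\bar L$, because a generator has no proper extension which is a generator. This proves (i).

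For $r=2$ the operator $\bar L$ is symmetric and nonpositive, and $1-\bar L$ is onto. Hence it is self-adjoint.
\end{proof}

By Duhamel's formula, any sequence satisfying \eqref{app} with $\pi=\nu$ also satisfies
\begin{equation}\label{duh}
u_i(t)=T_tu_i(0)+\int_0^tT_{t-s}\mathcal R_i(s)\,ds\longrightarrow T_tF\quad\text{in }L^r(\nu),\qquad t\le T.
\end{equation}

\section{Infinite volume case}

We first prove that Gibbs states are uniformly regular, and then extend Proposition \ref{approx} to the plane. Section 4.1 is local and holds on the torus as well.

\subsection{Local estimates for the shifted equation}

\begin{definition}\label{sol}
Let $O\subset M$ be open and $I=[t_0,\infty)$. A \emph{weak solution} of \eqref{sqe} in $I\times O$ consists of a filtered probability space, a cylindrical Wiener process $W$ on $L^2(M)$ relative to the filtration, and an adapted process $X$ with weakly continuous paths in $\mathcal D'(O)$, such that the following hold.

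(a) For all $\varphi\in C_c^\infty(O)$ and $1\le k\le n$, $\varphi\,\wick{X_\eps^k}$ converges in probability in $L^2_{\rm loc}(I;\C^{-1/2})$. The limits define $\wick{p(X)}$.

(b) Almost surely, for all $t\in I$, in $\mathcal D'(O)$,
\[
X_t=X_{t_0}+\int_{t_0}^t(AX_s-\wick{p(X_s)})\,ds+\sqrt2\,(W_t-W_{t_0}).
\]
\end{definition}

The definition contains no moment condition and no condition at infinity. We start with a deterministic estimate. Put $\Q_R=(-R^2,0]\times O_R$ and $\kappa_0=1/(n-1)$.

\begin{lemma}\label{down}
Let $\Xi\ge1$, and let $\xi_0,\dots,\xi_{n-1}$ have norm at most $\Xi$ in $L^\infty(-36,0;\C^{-\kappa_0}(\R^2))$. Let $Y\in C(\overline{\Q_6})\cap L^2(-36,0;C^{5/4}(\overline{O_6}))$ solve
\begin{equation}\label{shift}
(\partial_t-\Delta)Y=-b_nY^n+\sum_{k=0}^{n-1}\xi_kY^k
\end{equation}
in the interior of $\Q_6$. Then $\|Y(0)\|_{C^\alpha(O_4)}\le C\,\Xi^{2N}$, where $\alpha\in(0,1)$ and $C$ depend only on $n$ and $b_n$.
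\end{lemma}

\begin{proof}
\emph{Step 1: rescaling.} Let $\varrho\in(0,1]$. We write $\xi_k=f_k^\varrho+\dv g_k^\varrho$ with $f_k^\varrho=e^{\varrho^2\Delta}\xi_k$ and $g_k^\varrho=-\int_0^{\varrho^2}\nabla e^{s\Delta}\xi_k\,ds$. Lemma \ref{besov}(iii) gives
\[
|f_k^\varrho|\le C\varrho^{-\kappa_0}\Xi,\qquad|g_k^\varrho|\le C\varrho^{1-\kappa_0}\Xi.
\]
Given $z_0=(s_0,x_0)$ and a number $\lambda\ge1$, put
\[
\varrho=\lambda^{-(n-1)/2},\qquad u(t,x)=\lambda^{-1}Y(s_0+\varrho^2t,x_0+\varrho x).
\]
By the Leibniz rule, $u$ is a weak solution of
\begin{equation}\label{resc}
(\partial_t-\Delta)u=-b_nu^n+\sum_{k<n}\big(f_ku^k+\dv(g_ku^k)-g_k\cdot\nabla(u^k)\big).
\end{equation}
Here $f_k$ and $g_k$ are $\varrho^2\lambda^{k-1}f_k^\varrho$ and $\varrho\lambda^{k-1}g_k^\varrho$ in the new variables. Thus
\begin{equation}\label{small}
|f_k|+|g_k|\le C\varrho^{2-\kappa_0}\lambda^{n-2}\Xi=C_1\lambda^{-1/2}\Xi .
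\end{equation}
Suppose that $|u|\le2$ and $|f_k|+|g_k|\le1$ on $\Q_2$. Then \eqref{resc} has the form $(\partial_t-\Delta)u=\dv g+b\cdot\nabla u+f$, with $g,b,f$ bounded by a constant. The interior H\"older estimate for such equations [LSU68, Chapter III, Theorem 10.1] and the energy inequality give
\begin{equation}\label{dgnm}
\|u\|_{C^\alpha(\Q_1)}+\|\nabla u\|_{L^2(\Q_1)}\le C.
\end{equation}

\emph{Step 2: compactness.} We claim that there is an integer $i_0\ge2$ with the following property. If $u$ solves \eqref{resc} on $\Q_{i_0}$, with $|u|\le2$ and $|f_k|+|g_k|\le1/i_0$, then $|u(0,0)|<1$.

Otherwise there is a counterexample $u_i$ on $\Q_i$ for every $i$. By \eqref{dgnm} and its translates, a subsequence converges locally uniformly on $(-\infty,0]\times\R^2$. The terms containing $f_k$ and $g_k$ tend to zero as distributions. The limit is therefore a bounded classical solution of $(\partial_t-\Delta)u=-b_nu^n$ with $|u(0,0)|\ge1$. Since $n$ is odd, comparison with the solutions of $\dot y=-b_ny^n$ started from $\pm2$ at time $-S$ gives $|u(0,0)|\le((n-1)b_nS)^{-1/(n-1)}$. For large $S$ this is a contradiction.

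\emph{Step 3: the uniform bound.} Put $\omega=2/(n-1)\le1$ and $d(t,x)=\min(6-|x|,\sqrt{36+t})$. Let $z_0$ maximize $d^\omega|Y|$ on $\overline{\Q_6}$, and take $\lambda=|Y(z_0)|$. Suppose that
\[
\lambda\ge\max\big(1,(i_0C_1\Xi)^2\big)\qquad\text{and}\qquad d(z_0)\ge2i_0\varrho .
\]
On $z_0+\Q_{i_0\varrho}$ we then have $d\ge d(z_0)-i_0\varrho\ge d(z_0)/2$, and hence $|Y|\le2\lambda$. By \eqref{small} and Step 2, $|u(0,0)|<1$. But $|u(0,0)|=1$.

So either $\lambda\le C\,\Xi^2$, or $d(z_0)^\omega\lambda\le(2i_0)^\omega\varrho^\omega\lambda=(2i_0)^\omega$. In both cases $\max d^\omega|Y|\le C\,\Xi^2$. Since $d\ge1$ on $\Q_5$, we get $|Y|\le C\,\Xi^2$ there.

\emph{Step 4: the H\"older bound.} Take $\lambda=C_2\Xi^2$, with $C_2$ so large that $\varrho\le1/2$, $|Y|\le\lambda$ on $\Q_5$, and the right side of \eqref{small} is at most one. We apply \eqref{dgnm} around each point of $\{0\}\times O_4$. For pairs of points at distance at least $\varrho$ we use the uniform bound. This gives $\|Y(0)\|_{C^\alpha(O_4)}\le C\lambda\varrho^{-\alpha}\le C\lambda^N$.
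\end{proof}

\begin{proposition}\label{apriori}
Let $X$ be a weak solution in $[t_0,\infty)\times O$, and let $j+O_8\subset O$. For every $t\ge t_0+40$ the law of $X_t$ satisfies $(R_j)$, with constants depending only on $P$, $M$ and $s$.
\end{proposition}

\begin{proof}
We may assume $j=0$, $t=0$ and $t_0=-40$. Extend $W$ to all real times by an independent Wiener process, and define $Z$ as in Lemma \ref{gauss}. Then $Y=X-Z$ satisfies
\[
(\partial_t-\Delta)Y=g:=-Y-\wick{p(X)}\quad\text{in }(-40,\infty)\times O_8 .
\]
Let $\varphi\in C_c^\infty(O_8)$ equal one on $O_7$. Almost surely $\varphi g$ is locally square integrable in time with values in $\C^{-1/2}$. Put $Y'_t=\int_{-40}^te^{(t-s)\Delta}\varphi g_s\,ds$. The function $t^{-3/8}$ is locally square integrable and $t^{-7/8}$ is locally integrable. So by Lemma \ref{besov}(iii), $Y'$ is continuous with values in $\C^{1/4}$ and locally square integrable with values in $\C^{5/4}$. The difference $Y-Y'$ solves the heat equation in $(-40,\infty)\times O_7$ and is therefore smooth there. Hence $Y$ has the regularity required in Lemma \ref{down}. By weak continuity, $X_t-Z_t$ agrees with the continuous representative of $Y$ at every time $t>-40$.

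By \eqref{binom},
\begin{equation}\label{expand}
\wick{X_\eps^k}=\sum_{l=0}^k\binom kl\wick{Z_\eps^l}\;Y_\eps^{k-l}.
\end{equation}
Locally in $O_7$ and at each fixed time, $Y_\eps\to Y$ in $\C^{1/5}$ and $\wick{Z_\eps^l}\to\wick{Z^l}$ in probability in $\C^{-1/8}$. By Lemma \ref{besov}(i), \eqref{expand} holds without $\eps$ for almost every time, almost surely. This is the identification made in [RZZ17, Lemmas 3.6 and 4.4].

It follows that $Y$ solves \eqref{shift}, where each $\xi_k$ is a fixed linear combination of $\varphi$ and the $\varphi\,\wick{Z^l}$, $l\le n$. Let $\varphi'\in C_c^\infty(O_4)$ equal one on $O_{7/2}$, and put $\bar Y=\varphi'Y_0$. Lemmas \ref{down} and \ref{gauss}(ii) give
\[
\big\|\,\|\bar Y\|_\alpha\big\|_{L^q}\le Cq^{nN},\qquad q\ge1.
\]
By Lemma \ref{besov}(iv), $\|\bar Y_\eps\|_{\alpha/2}\le C\|\bar Y\|_\alpha$ and $\|\bar Y_\eps-\bar Y_\delta\|_{\alpha/2}\le C\eps^{\alpha/2}\|\bar Y\|_\alpha$ for $\delta\le\eps$. Since $Q_0\subset O_3$, we may replace $Y_\eps$ by $\bar Y_\eps$ in \eqref{expand} at time zero after multiplying by $\tc$. For $s<\alpha/2$, both bounds in $(R_0)$ now follow from Lemma \ref{besov}(i), H\"older's inequality and $(R_0)$ for $Z_0\sim\mu$. They then hold for larger $s$ as well.
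\end{proof}

To apply this to a measure we need a stationary solution. We use the superposition principle [Tre16, Theorem 2.5] in the following form. Let $\pi$ be a probability measure on $\R^m$ and $b\in L^1(\pi;\R^m)$, with $\int(\Delta f+b\cdot\nabla f)\,d\pi=0$ for all $f\in C_b^\infty$. Then, on any bounded time interval, $dx=b(x)\,dt+\sqrt2\,dW$ has a weak solution whose law at every time is $\pi$.

\begin{lemma}\label{stat}
Let $\nu$ be regular and infinitesimally invariant in $O$. There is a weak solution in $[t_0,\infty)\times O$ such that every $X_t$ has the law of $\phi|_O$ under $\nu$.
\end{lemma}

\begin{proof}
Choose an $L^2$-orthonormal sequence $(h_i)$ in $C_c^\infty(O)$ with dense span in $C_c^\infty(O)$. The map $\iota(\phi)=(\phi(h_i))_i$ identifies $\mathcal D'(O)$ with a Borel subset of $\R^{\mathbb N}$. Write $\beta_i=\beta_{h_i}\in L^2(\nu)$. Let $\beta_i^m$ be its conditional expectation given the first $m$ coordinates.

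The superposition principle applies to the law of these coordinates, with drift $(\beta_i^m)_{i\le m}$. It gives a solution $(x^m,W^m)$ on $[t_0,t_0+m]$, with $W^m(t_0)=0$. We keep it constant afterwards and set the remaining coordinates to zero. The drift part of $x_i^m$ has increments with second moment at most $|t-s|^2\|\beta_i\|_{L^2(\nu)}^2$. So the laws of $(x^m,W^m)$ are tight in $C([t_0,\infty);\R^{\mathbb N})^2$.

Let $(x,W)$ be a limit point. Each $x(t)$ has law $\iota_*\nu$. The $W_i$ are independent Brownian motions whose increments are independent of the past of $(x,W)$. Let $f$ be a bounded continuous function of finitely many coordinates. For large $m$,
\[
\E\Big|x_i^m(t)-x_i^m(t_0)-\sqrt2\,W_i^m(t)-\int_{t_0}^tf(x^m(s))\,ds\Big|\le(t-t_0)\|\beta_i^m-f\|_{L^1(\nu)}.
\]
We let $m\to\infty$ and then $f\to\beta_i$ in $L^1(\nu)$. This gives $dx_i=\beta_i(x)\,dt+\sqrt2\,dW_i$.

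Put $X_t=\iota^{-1}x(t)$, and complete $\sum_iW_ih_i$ by an independent cylindrical Wiener process on $L^2(M\setminus O)$. Condition (a) of Definition \ref{sol} follows from the regularity of $\nu$. The right side of (b) is then a continuous $\mathcal D'(O)$-valued process with coordinates $x_i(t)$. Hence $X_t$ is defined for all $t$, and (b) holds.
\end{proof}

\subsection{Gibbs states}

Let $M=\R^2$, and let $\sigma(O)$ be the $\sigma$-algebra generated by $\phi(h)$, $h\in C_c^\infty(O)$. We call a probability measure $\nu$ on $\mathcal D'(\R^2)$ a \emph{Gibbs state} if for every open disc $O$ there is a measurable $\Psi_O\ge0$ such that
\[
\nu=\Psi_Oe^{-V_O}\mu\ \text{ on }\sigma(O),\qquad\Psi_O(\cdot+h)=\Psi_O\ \ \mu\text{-a.e.\ for all }h\in C_c^\infty(O).
\]
The DLR equations of [GRS75, Section VII] give this representation with $\Psi_O$ depending only on the field on $\partial O$. So every Gibbs state in their sense is included.

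The \emph{cut-off measures} are $\nu_\Lambda=e^{-V_\Lambda}\mu/\int e^{-V_\Lambda}d\mu$. By a \emph{limit of cut-off measures} we mean a limit of $\nu_{\Lambda_i}$ in the sense of finite-dimensional distributions, where the $\Lambda_i$ are bounded Borel sets which eventually contain every disc. The measure used in [RZZ17, Section 4] and [Nag26] is of this kind.

\begin{theorem}\label{gibbs}
Let $\nu$ be a probability measure on $\mathcal D'(\R^2)$ which is

{\rm(a)} a Gibbs state, or

{\rm(b)} a limit of cut-off measures, or

{\rm(c)} regular and infinitesimally invariant.

\noindent Then $\nu$ is uniformly regular, with constants depending only on $P$ and $s$, and $\nu(\mathcal S'(\R^2))=1$. In cases {\rm(a)} and {\rm(b)} it is symmetrizing.
\end{theorem}

\begin{proof}
By Lemma \ref{stat} and Proposition \ref{apriori}, a measure which is regular and infinitesimally invariant in $j+O_8$ satisfies $(R_j)$ with constants depending only on $P$ and $s$. We call these constants universal. This proves uniform regularity in case (c).

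In case (a), let $O\supset j+O_8$ be a disc. Put $\nu_i=z_i^{-1}(\Psi_O\wedge i)e^{-V_O}\mu$, where the normalizing constants $z_i$ increase to one. By Lemma \ref{cm}, $\nu_i$ is regular and symmetrizing in $O$. So it satisfies $(R_j)$ with universal constants. The functions occurring in $(R_j)$ are $\sigma(O)$-measurable, and monotone convergence gives $(R_j)$ for $\nu$. In particular $\beta_h\in L^1(\nu)$. Dominated convergence now carries \eqref{ibp} from $\nu_i$ to $\nu$, in every disc $O$.

In case (b), Lemma \ref{cm} shows that for each $j$ and all large $i$, $\nu_{\Lambda_i}$ satisfies $(R_j)$ with universal constants. The embedding $\C^{-s}\subset\C^{-2s}$ is compact on distributions with a fixed compact support. So $\nu_{\Lambda_i}\to\nu$ weakly in $\C^{-1}_{\rm loc}$. On this space the functions occurring in $(R_j)$ are continuous, and Fatou's lemma gives $(R_j)$ for $\nu$. In \eqref{ibp} for $\nu_{\Lambda_i}$ we may replace $\wick{p(\phi)}$ by $p_\eps(\phi_\eps)$, with an error $O(\eps^\kappa)$ uniformly in large $i$. We let $i\to\infty$, using uniform integrability, and then $\eps\to0$. This gives \eqref{ibp} for $\nu$.

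In all cases $\sum_j(1+|j|)^{-3}\|\tc_j\phi\|_{-1}$ has finite expectation. Hence $\phi$ is almost surely tempered.
\end{proof}

The tightness obtained in case (b) also shows that limits of cut-off measures exist for every $P$.

\subsection{Strong uniqueness}

\begin{proposition}\label{approx2}
Proposition \ref{approx} holds for $M=\R^2$.
\end{proposition}

\begin{proof}
Put $R=\lceil1/\eps\rceil$ and $\ell=2R+20$, and identify $\T$ with $[-\ell/2,\ell/2)^2$. We apply Section 3.2, with the constants $c_\eps$ of the plane and with
\[
J=\{j:|j|_\infty\le R\},\qquad\zeta=\sum_{|j|_\infty\le R+3}\chi_j,\qquad w(x)=e^{|x|}.
\]
The function $\zeta$ equals one for $|x|_\infty\le R+3$ and vanishes for $|x|_\infty\ge R+4$. Its derivatives are bounded uniformly in $R$. The weight $w$ is Lipschitz on $\T$. For small $\eps$ the test functions of $F$ are supported in $\{\zeta=1\}$, and $C_F$ does not depend on $\eps$.

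We regard $\zeta\phi$ as a distribution on $\T$ and define
\[
u(t,\phi)=U(t,\Pi_m(\zeta\phi)).
\]
This is a time-dependent cylinder function on $\mathcal D'(\R^2)$, with test functions $\zeta e_i$. Its gradient is $\zeta\,DU$, and the second order part of $Lu$ is exactly that of \eqref{kolm}. Also
\[
\la\phi,A(\zeta DU)\ra=\la A\Pi_m(\zeta\phi),DU\ra+\la\phi,2\nabla\zeta\cdot\nabla DU+(\Delta\zeta)DU\ra .
\]
Therefore
\begin{align*}
\partial_tu-Lu={}&\sum_{j\in J}\la\chi_j\wick{p(\phi)}-B_j(\Pi_m(\zeta\phi)),DU\ra\\
&+\sum_{R<|j|_\infty\le R+3}\la\chi_j\wick{p(\phi)},DU\ra-\la\phi,2\nabla\zeta\cdot\nabla DU+(\Delta\zeta)DU\ra .
\end{align*}
Let $\partial J=\{j:R<|j|_\infty\le R+4\}$. The second line is bounded by
\[
C\sum_{j\in\partial J}\big(\|\chi_j\wick{p(\phi)}\|_{H^{-a/4}}+\|\chi_j\phi\|_{H^{-a/4}}\big)\|\tc_jDU\|_{H^{1+a/4}}.
\]
For $j\in\partial J$ we have $w\ge e^{R-1}$ on $Q_j$. So for large $m$, Proposition \ref{grad} gives
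\[
\|\tc_jDU\|_{L^2}\le C\Gamma_\eps e^{-R},\qquad\|\tc_jDU\|_{H^{1+a/2}}\le C\Gamma_\eps .
\]
By interpolation, $\|\tc_jDU\|_{H^{1+a/4}}\le C\Gamma_\eps e^{-cR}$, uniformly in $t\le T$ and $\phi$. By uniform regularity, the supremum over $t$ of the second line has $L^r(\pi)$-norm at most $C\Gamma_\eps Re^{-cR}$.

The first line is treated as in Proposition \ref{approx}. For $j\in J$ we have $\zeta=1$ on $Q_j$, so $B_j(\Pi_m(\zeta\phi))\to B_j(\zeta\phi)=B_j(\phi)$ boundedly as $m\to\infty$. Lemma \ref{consist} now gives
\[
\limsup_{\delta\to0}\limsup_{m\to\infty}\Big\|\sup_{t\le T}|\partial_tu-Lu|\Big\|_{L^r(\pi)}\le C\Gamma_\eps\big(R^2e^{-c\eps^{-\vartheta}}+Re^{-cR}\big).
\]
By \eqref{nelson} this tends to zero with $\eps$. Finally, $u(0,\phi)\to F(\zeta\phi)=F(\phi)$ boundedly as $m\to\infty$. A diagonal sequence satisfies \eqref{app}.
\end{proof}

\begin{theorem}\label{plane}
Let $\nu$ be any Gibbs state on the plane, any limit of cut-off measures, or any regular infinitesimally invariant probability measure.

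{\rm(i)} For every $1\le r<\infty$, the operator $(L,\FC)$ is closable in $L^r(\nu)$. Its closure generates a Markov $C_0$-semigroup $(T_t)$ of contractions which leaves $\nu$ invariant. No other $C_0$-semigroup on $L^r(\nu)$ has a generator extending $L$.

{\rm(ii)} If $\nu$ is symmetrizing, in particular in the first two cases, then $(L,\FC)$ is essentially self-adjoint in $L^2(\nu)$ and Markov unique.
\end{theorem}

\begin{proof}
By Theorem \ref{gibbs}, $\nu$ is uniformly regular and infinitesimally invariant. The proof of Theorem \ref{torus} applies, with Proposition \ref{approx2} in place of Proposition \ref{approx}.
\end{proof}

\begin{remark}
The range of $r$ is the whole range in which the question makes sense, since $LF$ is in general unbounded. The space $\FC$ may be replaced by any subspace that is dense in it for the graph norm, for instance the span of a suitable countable set. In case (ii), the closure of $\int\la DF,DG\ra\,d\nu$ is the only Dirichlet form whose generator extends $L$, whether or not quasi-regularity is required. The same holds on the torus.
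\end{remark}

\subsection{Uniqueness of weak solutions}

\begin{theorem}\label{weak}
Let $M$ and $\nu$ be as in Theorem \ref{torus} or Theorem \ref{plane}, and let $v$ be a probability density with respect to $\nu$. Then \eqref{sqe} has a weak solution in $[0,\infty)\times M$ with initial law $v\nu$, and it is unique in law. Every such solution satisfies $\Law(X_t)\ll\nu$ and
\begin{equation}\label{markov}
\E[F(X_t)\mid\mathcal F_s]=T_{t-s}F(X_s),\qquad0\le s\le t,\ F\in\FC .
\end{equation}
If $v\le C_0$, then $\Law(X_t)\le C_0\nu$ for all $t$.
\end{theorem}

\begin{proof}
Let $X'$ be the solution from Lemma \ref{stat} with $O=M$ and $t_0=-40$. Weighting the probability by $v(X_0')$ and restricting to $t\ge0$ gives existence.

Let $X$ be any weak solution with initial law $v\nu$. Conditioning on the events $\{v(X_0)\le k\}\in\mathcal F_0$ and letting $k\to\infty$ reduces all the claims to the case of bounded density. So let $v\le C_0$.

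We first give $X$ a past. Run $X'$ and its noise up to time zero. Given $X_0'=\phi$, with probability $v(\phi)/C_0$ continue with a sample of $(X,W)$ conditioned on $X_0=\phi$. Otherwise continue with $X'$. In both cases the later increments of the noise are those of a Wiener process independent of the past. We obtain a weak solution $\hat X$ in $[-40,\infty)\times M$ with $\Law(X_t)\le C_0\Law(\hat X_t)$ for $t\ge0$. By Proposition \ref{apriori}, the laws of $X_t$, $t\ge0$, are uniformly regular with common constants.

Fix $t>0$. The measure
\[
\pi=\frac13\Big(\nu+\Law(X_t)+\frac1t\int_0^t\Law(X_\tau)\,d\tau\Big)
\]
is uniformly regular. Take $u_i$ from Proposition \ref{approx} or \ref{approx2}, with this $\pi$, $r=1$ and $T=t$. Apply It\^o's formula to $\tau\mapsto u_i(t-\tau,X_\tau)$ on $[s,t]$. The gradient of $u_i$ is bounded, so the stochastic integral is a martingale. For $\mathcal F_s$-measurable $\xi$ with $|\xi|\le1$ we get
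\[
\big|\E[\xi u_i(0,X_t)]-\E[\xi u_i(t-s,X_s)]\big|\le3t\,\Big\|\sup_{\tau\le t}|\partial_\tau u_i-Lu_i|\Big\|_{L^1(\pi)}\longrightarrow0.
\]
Here $u_i(0,X_t)\to F(X_t)$ in $L^1$. By \eqref{duh}, $u_i(t-s)\to T_{t-s}F$ in $L^1(\nu)$.

With $s=0$ and $\xi=1$ we obtain $\E F(X_t)=\int v\,T_tF\,d\nu$. For $F\ge0$ this is at most $C_0\int F\,d\nu$, so $\Law(X_t)\le C_0\nu$. As $t$ was arbitrary, the same bound holds at time $s$. We can therefore pass to the limit for general $s$ and $\xi$, which proves \eqref{markov}. This identity extends to bounded measurable $F$ and determines all finite-dimensional distributions of $X$.
\end{proof}

\begin{remark}
If $\Law(X_t)\le\nu$ for all $t$, then condition (a) of Definition \ref{sol} holds automatically. So, started from $\nu$, the solutions considered in [RZZ17, Theorems 3.12(i) and 4.10(i)] belong to the class covered by Theorem \ref{weak}.
\end{remark}

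\end{document}
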